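\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\Sy}{\mathrm S}
\newcommand{\Al}{\mathrm A}
\newcommand{\Wedge}{{\textstyle\bigwedge}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Span}{\operatorname{Span}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Gr}{\operatorname{Gr}}
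\newcommand{\LG}{\mathrm{LG}}

\begin{document}

\title[Representations of symmetric groups]
{A birational classification of representations of symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Katsylo's conjecture for symmetric and alternating groups of
sufficiently large odd degree: two faithful linear representations of such
a group are equivariantly birationally isomorphic if and only if they have
the same dimension. In particular, every representation of such a symmetric
group has a rational field of invariants. In large even degree we reduce the
conjecture to the case of a single Specht module.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sect1}

Let $G$ be a linear algebraic group over an algebraically closed field $k$
of characteristic zero. Generically free representations of $G$ become
birationally isomorphic, as $G$-varieties, once enough trivial summands have
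been added to them. E.~B.~Vinberg~\cite{pv} asked for their birational
classification when nothing is added, and P.~I.~Katsylo proposed the
following answer.

\begin{conjecture}[\cite{katsylo}; see also {\cite[1.5.10]{popov}}]
\label{conj1}
A generically free representation of $G$ is determined, up to
$G$-equivariant birational isomorphism, by its dimension.
\end{conjecture}

Katsylo verified this for $\SL_2$, for $\PGL_2$, and for the symmetric
groups $\Sy_n$ with $n\le 4$. Z.~Reichstein and B.~Youssin~\cite{ry} solved
Vinberg's problem for diagonalizable groups and found that the conjecture
fails for many of them, as well as for certain wreath products. They singled
out two open cases: the groups $\Sy_n$ with $n\ge 5$, and connected
semisimple groups. Their invariant has since been refined
in~\cite{kpt} and in the theory of equivariant Burnside groups, which
distinguishes many more linear actions; see~\cite{kt1}, \cite{tyz} and the
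survey~\cite{kt2}. Linear actions on the plane are classified in~\cite{ctz}.
To our knowledge, Conjecture~\ref{conj1} has not been decided for any
$\Sy_n$ with $n\ge5$.

In this paper we will prove the conjecture for $\Sy_n$, and for the
alternating group $\Al_n$, when $n$ is large and odd. Denote the standard
$(n-1)$-dimensional representation of $\Sy_n$ by $W$. We shall call an
$\Sy_n$-variety or an $\Al_n$-variety {\em standard} if it is equivariantly
birationally isomorphic to $W\times\bbA^r$ for some $r\ge0$, with the
trivial action on $\bbA^r$. Our main result is the following.

\begin{thm} \label{thm1}
Let $G=\Sy_n$ or $\Al_n$, where $n$ is odd and sufficiently large. Then
every faithful representation of $G$ is standard. In particular,
Conjecture~\ref{conj1} holds for $G$.
\end{thm}

Equivalently, for every $N$, all embeddings $G\hookrightarrow\GL_N(k)$ are
conjugate in the Cremona group of rank $N$. Note that no lower bound on $N$
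is imposed.

For even $n$ our argument covers every faithful irreducible representation
except the Specht module $S^{(n-2,2)}$ and its twist by the sign character.
We have not been able to decide whether these two are standard.

\begin{thm} \label{thm2}
Let $G=\Sy_n$ or $\Al_n$, where $n$ is even and sufficiently large, and let
$V$ be a faithful representation of $G$. Then $V$ is standard, except
possibly when $V$, as an $\Al_n$-module, is the direct sum of $S^{(n-2,2)}$
and at most $n-2$ copies of the trivial module. Moreover,
Conjecture~\ref{conj1} holds for $G$ if and only if $S^{(n-2,2)}$ is
standard.
\end{thm}

\subsection*{Fields of invariants}
The field $k(V)^{\Sy_n}$ is stably rational over $k$ for every
representation $V$. Whether it is rational is a more delicate question. For
$n=5$ this question is central to N.~I.~Shepherd-Barron's proof~\cite{sb2}
that the moduli space of curves of genus six is rational.

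\begin{cor} \label{cor1}
Let $n$ be sufficiently large and let $V$ be a representation of $\Sy_n$.
If $n$ is even, assume that $V$ is not one of the exceptions in
Theorem~\ref{thm2}. Then $k(V)^{\Sy_n}$ is purely transcendental over $k$.
\end{cor}

Indeed, if $V$ is faithful, then $k(V)^{\Sy_n}$ is purely transcendental
over the rational field $k(W)^{\Sy_n}$. Otherwise $\Sy_n$ acts by changing
the signs of some of the coordinates, and the assertion is clear.

\subsection*{The method of proof}
An irreducible representation is standard as soon as it has a non-trivial
equivariant fibration into affine subspaces of dimension at least $n-1$;
see Section~\ref{sect2}. Fibrations of this kind underlie the double bundle
method of F.~A.~Bogomolov and Katsylo~\cite{bk} and the method of covariants
of~\cite{sb1}; an account of both is given in~\cite[Section 2.2]{boehning}.
The difficulty is to find one for each of the Specht modules $S^\lambda$.
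Which construction applies depends on the {\em depth} $n-\lambda_1$ of the
partition $\lambda$.

Modules of dimension at least $n^42^n$ are handled in Section~\ref{sect3}
by the Tsen--Lang theorem. The two modules of depth two are treated in
Section~\ref{sect4}; for odd $n$ we pass to non-linear models of them.
Modules of bounded depth at least three are treated in Section~\ref{sect5}
by the double bundle method. There the rank estimate that this method
requires is deduced from the symmetry of the problem.

The main construction, in Section~\ref{sect6}, covers the remaining modules.
To a vector $v$ we attach a skew-adjoint operator on an auxiliary Specht
module of odd dimension. The operator has corank one, and its kernel does
not change if $v$ is moved in an affine subspace of small codimension.
Theorems~\ref{thm1} and~\ref{thm2} are deduced in Section~\ref{sect7}.

\section{Linear fibrations}
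\label{sect2}

All varieties are assumed to be irreducible, and $G$ denotes a finite
group. A $G$-variety is then generically free if and only if it is
{\em faithful}, i.e., $G$ acts faithfully on it. We write $X\sim Y$ if $X$
and $Y$ are birationally isomorphic as $G$-varieties. Groups always act
trivially on $\bbA^r$.

We shall use the no-name lemma in the following form; see~\cite{bk}
and~\cite[Lemma 4.4]{cgr}.

\begin{lem} \label{lem.noname}
Let $\Gamma$ be a linear algebraic group, $Z$ be a generically free
$\Gamma$-variety and $\cE$ be a $\Gamma$-vector bundle of rank $r$ on $Z$.
Then over a dense invariant open subset of $Z$, the $\Gamma$-vector bundle
$\cE$ is isomorphic to $Z\times\bbA^r$. \qed
\end{lem}

\begin{defn} \label{def.lin}
Let $\cE$ be a $G$-vector bundle on a $G$-variety $Z$. A dominant
equivariant rational map $\pi\colon\cE\dashrightarrow Y$ is a {\em linear
fibration} if it is defined on a dense open subset $\cE^0$ such that every
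non-empty fiber of $\pi|_{\cE^0}$ is open in an affine subspace of some
$\cE_z$. Taking $Z$ to be a point, we obtain the notion of a linear
fibration of a representation.
\end{defn}

When we construct a linear fibration, the target will always be tacitly
replaced by the closure of the image.

\begin{lem} \label{lem.base}
If $Z$ is faithful and $\pi\colon\cE\dashrightarrow Y$ is a linear
fibration, then $Y\sim Z\times\bbA^c$, where $c=\dim(Y)-\dim(Z)$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem.noname} we may assume $\cE=Z\times\bbA^r$. Let $(z,p)$ be
a general point of $\cE$. Then $\pi$ is smooth at $(z,p)$, and its fiber
through this point is open in an affine subspace of $\{z\}\times\bbA^r$ of
codimension $c$. Choose a complementary $c$-dimensional affine subspace
$L\subset\bbA^r$ through $p$. The restriction of $\pi$ to $Z\times L$ is
equivariant and \'etale at $(z,p)$. Hence it is dominant and generically
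finite. Its fibers in $\cE^0$ are open subsets of affine spaces, so it has
degree one.
\end{proof}

\begin{lem} \label{lem.cancel}
Let $V$ and $V_0$ be representations of $G$, with $V_0$ faithful, and let
$\pi\colon V\dashrightarrow Y$ be a linear fibration.

\smallskip
(a) $V_0\times Y\sim V_0\times\bbA^{\dim(Y)}$.

\smallskip
(b) If $Y$ is faithful, then $V\sim Y\times\bbA^m$, where
$m=\dim(V)-\dim(Y)$.

\smallskip
(c) If $Y$ is faithful and $m\ge\dim(V_0)$, then
$V\sim V_0\times\bbA^{\dim(V)-\dim(V_0)}$.
\end{lem}

\begin{proof}
(a) Apply Lemma~\ref{lem.base} to $V_0\times V\dashrightarrow V_0\times Y$,
with $Z=V_0$.

(b) The affine subspace $v+\ker(d\pi_v)$ is constant on the general fibers
of $\pi$, so it depends rationally on $\pi(v)$. Thus $V$ is birationally
isomorphic to an invariant affine subbundle of $Y\times V$. Averaging a
rational section over $G$, we turn it into a $G$-vector bundle. Now apply
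Lemma~\ref{lem.noname}.

(c) By (b) and Lemma~\ref{lem.noname},
$V\sim Y\times V_0\times\bbA^{m-\dim(V_0)}$. Now apply (a).
\end{proof}

\begin{defn}
For a non-zero representation $V$ of $G$, let $c_G(V)$ be the smallest
{\em positive} value of $\dim(Y)$, as $V\dashrightarrow Y$ ranges over the
linear fibrations of $V$.
\end{defn}

\begin{lem} \label{lem.ind}
Let $H$ be a subgroup of $G$ and $V_0$ be a non-zero $H$-submodule of $V$.
Then $c_G(V)\le[G:H]\,c_H(V_0)$.
\end{lem}

\begin{proof}
Let $p\colon V\to V_0$ be an $H$-equivariant projection and
$\pi_0\colon V_0\dashrightarrow Y_0$ be a non-constant linear fibration. The
$H$-equivariant maps $G\to Y_0$ form a $G$-variety isomorphic to
$Y_0^{[G:H]}$. Send $v\in V$ to the map $g\mapsto\pi_0(p(gv))$. This
rational map is $G$-equivariant and non-constant, and its fibers are finite
intersections of open subsets of affine subspaces.
\end{proof}

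\subsection*{Specht modules}
From now on $G=\Sy_n$ or $\Al_n$, with $n\ge5$, and $P=W\oplus k$ is the
permutation representation $k^n$. Our reference for the facts recalled here
is~\cite{jk}.

For a partition $\lambda$ of $n$, we denote the conjugate partition by
$\lambda'$, the Specht module by $S^\lambda$, and its dimension by
$f^\lambda$. If $\lambda$ has depth $d$, we write $\lambda=(n-d,\mu)$, where
$\mu$ is a partition of $d$. The module $S^\lambda$ is defined over $\bbQ$
and carries a positive definite invariant form $(\ ,\ )$. It is faithful if
$f^\lambda>1$. If $\lambda\ne\lambda'$, it remains irreducible over $\Al_n$.
If $\lambda=\lambda'$, it splits into two non-isomorphic irreducible
$\Al_n$-modules, which are interchanged by the odd permutations.

\begin{prop} \label{prop.crit}
Let $V$ be a faithful irreducible representation of $G$. If
$c_G(V)\le\dim(V)-n+1$, then $V$ is standard.
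\end{prop}

\begin{proof}
Let $\pi\colon V\dashrightarrow Y$ be a linear fibration with
$\dim(Y)=c_G(V)$. By Lemma~\ref{lem.cancel}(c) it suffices to show that $Y$
is faithful. Assume the contrary. Then $\Al_n$ acts trivially on $Y$, so the
closure $F$ of the fiber through a general point $v$ is an $\Al_n$-invariant
affine subspace. It contains the barycenter of the orbit $\Al_nv$, which is
$0$. Thus $F$ is an $\Al_n$-submodule containing $v$. There are only
finitely many submodules, so $F=V$. This contradicts $\dim(Y)>0$.
\end{proof}

\begin{lem} \label{lem.red}
Let $V=V_1\oplus V_2$ be a representation of $G$, with $V_1$ faithful.

\smallskip
(a) If $V_1$ is standard or $\dim(V_2)\ge n-1$, then $V$ is standard.

\smallskip
(b) If $f^\lambda>1$, then
$S^\lambda\sim\bbP(S^\lambda)\times\bbA^1\sim S^{\lambda'}$.
\end{lem}

\begin{proof}
(a) By Lemma~\ref{lem.noname}, $V\sim V_1\times\bbA^{\dim(V_2)}$ and
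$V_1\times\bbA^{n-1}\sim V_1\times W\sim W\times\bbA^{\dim(V_1)}$.

(b) The two modules differ by the sign character, so they have the same
projectivization. It is faithful, because $G$ has trivial center. Now apply
Lemma~\ref{lem.cancel}(b).
\end{proof}

\section{Representations of large dimension}
\label{sect3}

Recall the Tsen--Lang theorem, in the form given in~\cite{lang}
and~\cite{nagata}: over a field of transcendence degree $i$ over $k$, any
$N$ quadratic forms in more than $2^iN$ variables have a non-trivial common
zero.

\begin{prop} \label{prop.large}
Let $n\ge20$ and let $V$ be an irreducible $G$-submodule of $S^\lambda$. If
$f^\lambda\ge n^42^n$, then $V$ is standard.
\end{prop}

\begin{proof}
The form $(\ ,\ )$ is either non-degenerate or zero on $V$. Let $\cC$ be the
set of products of two disjoint transpositions in the first case, and the
set of transpositions in the second. In both cases $(\ ,\ )$ pairs $V$
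perfectly with $gV$, and the subspace $gV$ is the same for all $g\in\cC$.
Since each $g$ is an involution and $\Al_n$ acts faithfully on $V$, the
quadratic forms $q_g(v)=(v,gv)$ on $V$ are pairwise distinct. They define an
equivariant map $q\colon V\to k^{\cC}$, where $G$ acts on $\cC$ by
conjugation, and the closure $Z$ of $q(V)$ is faithful. Set
$N=|\cC|\le n^4/8$ and $r=N+n$.

The field $K=k(W)^G$ has transcendence degree $n-1$. By
Lemma~\ref{lem.noname}, the equivariant rational maps $W\dashrightarrow V$
form a $K$-vector space $V_K$ of dimension $\dim(V)$, and $q$ induces $N$
quadratic forms on $V_K$. We claim that they vanish on a common
$r$-dimensional subspace. Suppose they vanish on a subspace $\Lambda$ of
dimension $j<r$, and let $\Lambda^\perp$ be its orthogonal with respect to
all $N$ forms. Then
\[ \dim(\Lambda^\perp/\Lambda)\ge n^42^{n-1}-r(N+1)
\ge n^42^{n-1}-n^8>2^{n-1}N\, . \]
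Thus $\Lambda$ can be enlarged, by the Tsen--Lang theorem. This proves the
claim.

We obtain an equivariant rational map $W\dashrightarrow\Gr(r,V)$ whose
values are subspaces on which $q$ vanishes. By Lemma~\ref{lem.noname} there
is an equivariant rational map $Z\dashrightarrow W$ whose image meets its
domain. Denote the composition by $z\mapsto\Lambda(z)$, and let $\pi$ send
$v$ to the pair consisting of $z=q(v)$ and the affine subspace
$v+\Lambda(z)$. The restriction of $q$ to $v+\Lambda(z)$ is an affine-linear
map. Hence the fibers of $\pi$ are affine subspaces of dimension at least
$r-N=n$. Since $\pi$ is not constant, Proposition~\ref{prop.crit} applies.
\end{proof}

\section{Representations of depth two}
\label{sect4}

In this section $G=\Sy_n$.

\subsection*{The exterior square}

\begin{prop} \label{prop.wedge}
If $n\ge6$, then $S^{(n-2,1,1)}=\Wedge^2W$ is standard.
\end{prop}

\begin{proof}
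We view the elements of $V=\Wedge^2W$ as skew-adjoint operators on $W$. If
$n$ is even, then $v\mapsto\ker(v)$ is a linear fibration
$V\dashrightarrow\bbP(W)$, and Proposition~\ref{prop.crit} applies.

Suppose $n=2m+1$, with $m\ge3$. Let $Y$ be the variety of unordered
orthogonal decompositions $W=\Pi_1\oplus\dots\oplus\Pi_m$ into planes. The
kernel of the action of the orthogonal group of $W$ on $Y$ is $\{\pm1\}$, so
$Y$ is a faithful $G$-variety. For general $v\in V$ the eigenspaces of $v^2$
form such a decomposition. Thus $V$ is birationally isomorphic to the vector
bundle on $Y$ with fiber $\bigoplus\Wedge^2\Pi_i$, and
$V\sim Y\times\bbA^m$.

Let $Y^+$ be the variety of such decompositions together with a
non-isotropic line $\ell_i$ in each $\Pi_i$. Projecting a vector to the
planes $\Pi_i$ gives a linear fibration $Y\times W\dashrightarrow Y^+$. By
Lemma~\ref{lem.base}, $Y^+\sim Y\times\bbA^m\sim V$.

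Now let $Z\subset\Gr(m,W)$ be the faithful $G$-variety of non-degenerate
subspaces $U$, and let $\cE$ be the vector bundle on $Z$ with fiber
$\Hom(U,U^\perp)$. For general $\phi\in\cE$, the eigenlines $\ell_i$ of
$\phi^*\phi$ and the planes $\Pi_i=\ell_i\oplus\phi(\ell_i)$ define a point
of $Y^+$. The fiber of this map $\cE\dashrightarrow Y^+$ over a given point
is a non-empty open subset of
$\bigoplus\Hom(\ell_i,\Pi_i\cap\ell_i^\perp)$. Hence
$Y^+\sim Z\times\bbA^{m^2-m}$ by Lemma~\ref{lem.base}. Since $m^2-m\ge2m$,
we obtain
\[ V\sim Z\times W\times\bbA^{m^2-3m}\, . \]
Finally, $Z\times W$ is standard by Lemma~\ref{lem.cancel}(a), applied to
the linear fibration $W^m\dashrightarrow Z$ which takes $m$ vectors to their
span.
\end{proof}

\subsection*{The Lagrangian Grassmannian}
The next proof uses the action of $(\SL_2)^n\rtimes\Sy_n$ on the Lagrangian
Grassmannian. This action is familiar from the study of principal minors of
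symmetric matrices~\cite{hs}.

\begin{prop} \label{prop.22}
If $n\ge9$ is odd, then $V=S^{(n-2,2)}$ is standard.
\end{prop}

Let $D=D_1\oplus\dots\oplus D_n$ be an orthogonal sum of symplectic planes,
where $D_i$ has a basis $e_i,f_i$ with $\omega(e_i,f_i)=1$. The group
$\Gamma=(\SL_2)^n$ acts on $D$, and $G$ permutes the summands. We let
$x\in P$ act on $D_i$ as multiplication by $x_i$, and define a
skew-symmetric form by $\omega_x(u,u')=\omega(xu,u')$. Let $\LG$ be the
variety of Lagrangian subspaces of $D$; it has dimension $\binom{n+1}2$. Let
$\cL$ be the tautological bundle on $\LG$. For a $\Gamma\rtimes G$-variety
$X$ we write $X/\Gamma$ for a $G$-variety with function field $k(X)^\Gamma$,
and we set $Y=\LG/\Gamma$.

Set $E=\Span(e_1,\dots,e_n)$ and $e=e_1+\dots+e_n$. The point $[e]$ is fixed
by $G$, and its $\Gamma$-orbit $O$ is open in $\bbP(D)$. Its stabilizer
$\Gamma_e$ is generated by the transformations
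\begin{equation} \label{e.stab}
(e_i,f_i)\mapsto(e_i,\,f_i+a_ie_i)\quad\text{and}\quad
(e_i,f_i)\mapsto(te_i,\,t^{-1}f_i)\, .
\end{equation}
If $X$ maps equivariantly to $O$, with fiber $X_e$ over $[e]$, then
$X/\Gamma\sim X_e/\Gamma_e$.

For a subspace $J\subset E$, let $J^\circ\simeq(E/J)^*$ be its orthogonal in
$\Span(f_1,\dots,f_n)$. The Lagrangians $L$ with $L\cap E=J$ form a dense
open subset of those containing $J$. They correspond to the symmetric forms
$\sigma\in\Sym^2(E/J)$ on $J^\circ$, via
\begin{equation} \label{e.chart}
L=\{\xi+u\mid \xi\in J^\circ,\ u\in E,\
\omega(u,\eta)=\sigma(\xi,\eta)\text{ for all }\eta\in J^\circ\}\, .
\end{equation}
The transformations~\eqref{e.stab} take $\sigma$ to $\sigma+\sum a_ie_i^2$
and to $t^2\sigma$, respectively. Hence the rational quotient of this chart
by $\Gamma_e$ is $\bbP(V_J)$, where
\[ V_J=\Sym^2(E/J)/\Span(e_1^2,\dots,e_n^2)\, . \]

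Let $P^0\subset P$ be the set of points with distinct coordinates, and let
$J(x)=\Span(e,xe)$ for $x\in P^0$. By Lagrange interpolation,
\begin{equation} \label{e.lagr}
p\mapsto\sum_i\frac{p(x_i)}{\prod_{j\ne i}(x_i-x_j)}\,f_i
\end{equation}
identifies the polynomials of degree $\le n-3$ with $J(x)^\circ$. The form
$e_i^2$ becomes a non-zero multiple of $(p_1,p_2)\mapsto p_1(x_i)p_2(x_i)$.
Since $2(n-3)\ge n-1$, the $e_i^2$ are linearly independent in
$\Sym^2(E/J(x))$. They are therefore independent in
$\Sym^2(E/ke)\simeq\Sym^2W\simeq P\oplus V$, so that $V_{ke}\simeq V$.
Considering the fiber of $\bbP(\cL)\to\bbP(D)$ over $[e]$, we conclude that
\begin{equation} \label{e.PV}
\bbP(\cL)/\Gamma\sim\bbP(V)\, .
\end{equation}

\begin{lem} \label{lem.LG}
Let $n\ge9$ be odd. Then

\smallskip
(a) $P\times Y$ is standard, and

\smallskip
(b) $(\Gamma/\{\pm1\})\rtimes G$ acts generically freely on $\LG$.
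\end{lem}

\begin{proof}
Let
\[ I=\{(x,L,[u])\in P^0\times\LG\times O\mid u\in L,\ xu\in L\}\, . \]
The plane $\Span(u,xu)$ is always isotropic. Hence $I$ is irreducible of
dimension $n+(2n-1)+\binom{n-1}2=\dim(P\times\LG)$. We claim that the
projection $I\to P\times\LG$ is birational. Its fiber over $(x,L)$ is open
in the projectivized kernel of $\omega_x|_L$, so it suffices to find one
point of $I$ at which this kernel is a line.

Take $u=e$, and let $L$ be given by~\eqref{e.chart} with $J=J(x)$. We choose
$\sigma$ so that the monomials are orthonormal under the
identification~\eqref{e.lagr}. The functional $\omega_x(xe,\cdot)$ on
$L/J\simeq J^\circ$ takes a polynomial to its coefficient in degree $n-3$.
Therefore the kernel of $\omega_x$ on $L/ke$ is isomorphic to the kernel of
the induced form on polynomials of degree $\le n-4$. This form is
$\sigma(\xi,x\eta)-\sigma(x\xi,\eta)$. Its matrix in the monomial basis has
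entries $\pm1$ next to the diagonal and zeros elsewhere. It is invertible,
because its size $n-3$ is even. This proves the claim.

(a) By the claim, $P\times Y\sim I/\Gamma$. Passing to the fiber over $[e]$,
we see that $I/\Gamma$ is birationally isomorphic to the projectivization of
the $G$-vector bundle on $P^0$ with fibers $V_{J(x)}$. It is standard by
Lemma~\ref{lem.noname}.

(b) The space $V_{J(x)}$ is non-zero and the $e_i^2$ are independent, so the
stabilizer in $\Gamma_e$ of a general $\sigma\in\Sym^2(E/J(x))$ is
$\{\pm1\}$. By the claim, the stabilizer in $\Gamma$ of a general point of
$\LG$ is also $\{\pm1\}$.

It remains to show that $Y$ is faithful. If it is not, then an $n$-cycle
$g\in\Al_n$ acts trivially on $Y$. By Rosenlicht's theorem, a general
$L\in\LG$ is then fixed by $\gamma g$ for some $\gamma\in\Gamma$. The
element $(\gamma g)^n$ lies in $\Gamma$ and fixes $L$, so it equals $\pm1$.
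Changing the sign of $\gamma$ if necessary, we may assume that it equals
$1$. Then $\gamma g$ is conjugate to $g$ under $\Gamma$. On the other hand,
$g$ has $n$ eigenspaces in $D$, each of dimension two, so its fixed locus in
$\LG$ has dimension at most $n$. Thus $\binom{n+1}2\le\dim(\Gamma)+n=4n$,
which is false for $n\ge9$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.22}]
Since $n$ is odd, $-1\in\Gamma$ acts trivially on $\cL\otimes\det(\cL)$. By
Lemmas~\ref{lem.LG}(b) and~\ref{lem.noname}, this bundle is generically
trivial as a $\Gamma\rtimes G$-bundle. Hence
$\bbP(\cL)/\Gamma\sim Y\times\bbA^{n-1}$. By~\eqref{e.PV},
\[ V\sim\bbP(V)\times\bbA^1\sim Y\times\bbA^n\sim Y\times P\, , \]
and this is standard by Lemma~\ref{lem.LG}(a).
\end{proof}

\section{Representations of bounded depth}
\label{sect5}

We continue to assume that $G=\Sy_n$.

\begin{prop} \label{prop.three}
Let $n\ge8$ and let $V=S^{(n-3,3)}$ or $S^{(n-3,1,1,1)}$. Then
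$c_G(V)\le8n^2$.
\end{prop}

\begin{proof}
We realize $V$ as the space of functions $v_{ijl}$ of three distinct indices
such that $\sum_lv_{ijl}=0$ for all $i\ne j$. These functions are symmetric
for the first module (Case 1) and alternating for the second (Case 2). Below
$w_{ij}$ denotes a skew-symmetric function and $s_{ij}$ a symmetric function
of two distinct indices.

In Case 1, let $U$ be the space of all $w$ with zero row sums, $U'$ be the
space of all $s$ modulo the functions $h_i+h_j$, and
\[ \Delta_{ijl}(w,s)=s_{ij}(w_{il}+w_{jl})+s_{il}(w_{ij}+w_{lj})
+s_{jl}(w_{ji}+w_{li})\, . \]
In Case 2, let $U$ be the space of all $w$ modulo the functions $h_i-h_j$,
$U'$ be the space of all $s$ with zero row sums, and
\[ \Delta_{ijl}(w,s)=(w_{ij}+w_{jl}+w_{li})(s_{ij}+s_{jl}+s_{li})\, . \]
In both cases $U\simeq\Wedge^2W$ and $\dim(U')=\dim(U)-1$, and
\[ b_v(w,s)=\sum_{i<j<l}v_{ijl}\,\Delta_{ijl}(w,s) \]
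is a bilinear form on $U\times U'$ which depends linearly and equivariantly
on $v$. (In Case 1 it equals the sum of $v_{ijl}s_{ij}w_{il}$ over all
ordered triples, and this sum vanishes for $s_{ij}=h_i+h_j$.) Let
$N(v)\subset U$ and $N'(v)\subset U'$ be its left and right kernels, so that
$\dim N(v)=\dim N'(v)+1$. We claim that
\begin{equation} \label{e.16}
\dim N(v)\le16\quad\text{for general $v$.}
\end{equation}
The proposition follows from this claim. Indeed, $v\mapsto N(v)$ is a linear
fibration with values in a Grassmannian of dimension at most
$16\dim(U)\le8n^2$. It is not constant, because $U$ is irreducible of
dimension greater than $16$.

To prove~\eqref{e.16}, let $v$ be general and write $N=N(v)$, $N'=N'(v)$.
The rank of $b_{v+tv'}$ never exceeds the rank of $b_v$. To first order in
$t$ this gives
\begin{equation} \label{e.tangent}
b_{v'}(w,s)=0\quad\text{for all $v'\in V$, $w\in N$ and $s\in N'$.}
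\end{equation}
We will also use the following {\em symmetry principle}. For any subspace
$U_0\subset U$, the general value of $\dim(N(v)\cap U_0)$ is unchanged when
$U_0$ is replaced by $gU_0$; this is because $N(gv)=gN(v)$. The same holds
for $N'$. Only finitely many subspaces will occur, and we take $v$ to be
general for all of them.

Say that an element of $U$ or $U'$ {\em vanishes on} a set $T$ of indices if
it has a representative which is zero on all pairs from $T$. An element that
vanishes on every six-element set is zero, since the functions $h_i\pm h_j$
are characterized by equations in at most four indices. Suppose that,
whenever $|T|=7$ and $a\in T$, every element of $N$ vanishing on $T-\{a\}$
vanishes on $T$. Then an element of $N$ which vanishes on one six-element
set vanishes on all of them, so $\dim(N)\le\binom62=15$. The same argument
applies to $N'$.

Now assume that~\eqref{e.16} fails, and fix $T$ with $|T|=7$. By the above
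and the symmetry principle, for each $a\in T$, general elements $w^a\in N$
and $s^a\in N'$ vanishing on $T-\{a\}$ do not vanish on $T$. Choose
representatives which are zero on $T-\{a\}$, and set
\[ z^a_j=w^a_{aj}\, ,\qquad y^a_j=s^a_{aj}\qquad(j\in T-\{a\})\, . \]
All indices below lie in $T$. Note that $\Delta(w^a,s^b)$ is zero on every
triple which does not contain both $a$ and $b$.

\smallskip
Case 1. Here $z^a\ne0$ and $y^a$ is not constant. Hence some sum
$z^a_i+z^a_j$ and some difference $y^a_i-y^a_j$ are non-zero. By the
symmetry principle, they are non-zero for all $i\ne j$. We
apply~\eqref{e.tangent}, taking for $v'$ the coefficients of a product
$(X_a-X_{a'})(X_i-X_{i'})(X_j-X_{j'})$ with six distinct indices.

For $a\ne b$ we have
\[ \Delta_{abj}(w^a,s^b)=(y^b_a-y^b_j)(z^a_b+z^a_j)-y^b_az^a_b\, . \]
Taking $i=b$, we see that the non-zero number $(y^b_a-y^b_j)(z^a_b+z^a_j)$
does not depend on $j$. Since $b$ is arbitrary, it follows that the entries
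of $z^a$ are pairwise distinct. Next,
$\Delta_{aij}(w^a,s^a)=y^a_iz^a_j+y^a_jz^a_i$, so~\eqref{e.tangent} gives
\[ \frac{y^a_i-y^a_{i'}}{z^a_i-z^a_{i'}}
+\frac{y^a_j-y^a_{j'}}{z^a_j-z^a_{j'}}=0\, . \]
Splitting $T-\{a\}$ into three pairs, we obtain three non-zero numbers, any
two of which add up to zero. This is impossible.

\smallskip
Case 2. This time $z^a_i\ne z^a_j$ and $y^a_i+y^a_j\ne0$ for all $i\ne j$.
Taking for $v'$ the boundary of a tetrahedron, we obtain
$\Delta_{aij}+\Delta_{ajl}+\Delta_{ali}=\Delta_{ijl}$ on $N\times N'$, for
any four distinct indices. For $a\ne b$ this shows that
\begin{equation} \label{e.kappa}
\Delta_{abj}(w^a,s^b)=(z^a_b-z^a_j)(y^b_a+y^b_j)
\end{equation}
does not depend on $j$. It is non-zero, so $y^b$ is not constant. Next,
$\Delta_{aij}(w^a,s^a)=(z^a_i-z^a_j)(y^a_i+y^a_j)$, and the same identity
says that $y^a$, $z^a$ and $(1,\dots,1)$ are linearly dependent. Thus the
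entries of $y^a$ are pairwise distinct, and~\eqref{e.kappa} remains
independent of $j$ when $z^a$ is replaced by $y^a$.

Put $p=y^a_b$ and $q=y^b_a$. We have shown that
\[ (p-y^a_j)(q+y^b_j)=\kappa\quad\text{and}\quad
(q-y^b_j)(p+y^a_j)=\kappa' \]
for some constants $\kappa$ and $\kappa'$. Hence
$2q(p^2-u^2)=\kappa(p+u)+\kappa'(p-u)$ for the five distinct values
$u=y^a_j$, and so $q=0$. This holds for all $a\ne b$, which is impossible
because $y^b\ne0$.
\end{proof}

\begin{cor} \label{cor.bounded}
Let $\mu$ be a fixed partition of $d\ge3$. Then $V=S^{(n-d,\mu)}$ is
standard for all sufficiently large $n$.
\end{cor}

\begin{proof}
By the hook formula, $\dim(V)=(1+o(1))\binom ndf^\mu$. If $\mu$ has a row or
a column of length at least three, then the restriction of $V$ to
$\Sy_{n-d+3}$ contains one of the modules of Proposition~\ref{prop.three}.
Lemma~\ref{lem.ind} then gives $c_G(V)\le8n^{d-1}$.

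Otherwise $\mu=(2,1)$ or $(2,2)$, and $f^\mu=2$. The restriction of $V$ to
$H=\Sy_{n-d}\times\Sy_d$ contains $S^\mu$, with the trivial action of
$\Sy_{n-d}$. The map $S^\mu\dashrightarrow\bbP(S^\mu)$ shows that
$c_H(S^\mu)=1$. Hence $c_G(V)\le\binom nd=(\frac12+o(1))\dim(V)$. In both
cases Proposition~\ref{prop.crit} applies.
\end{proof}

\section{Skew-adjoint covariants of corank one}
\label{sect6}

The purpose of this section is to prove the following estimate. Here again
$G=\Sy_n$.

\begin{thm} \label{thm.gram}
Let $\lambda=(n-d,\mu)$ be a partition of $n$ with $\lambda_1>\lambda_2$,
and let $2\le t\le n/2-1$. Suppose that either $\mu_1\ge t$ and
$\alpha=(n-t,t)$, or $\mu'_1\ge t$ and $\alpha=(n-t,1^t)$. If $f^\alpha$ is
odd and $(f^\alpha)^4\le f^\lambda$, then
\[ c_G(S^\lambda)\le C\,n^{10}\binom n{d-t}f^\mu\, , \]
where $C$ is an absolute constant.
\end{thm}

\subsection*{The Gram operator}
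We begin with a classical result of Murnaghan and Littlewood. We recall its
proof in order to make clear that $n$ need not be large compared with $d$.

\begin{lem} \label{lem.ML}
Let $\lambda=(n-d,\mu)$, $\alpha=(n-t,\bar\alpha)$ and
$\beta=(n-t',\bar\beta)$ be arbitrary partitions of $n$. The multiplicity
$g_{\alpha\beta}^\lambda$ of $S^\lambda$ in $S^\alpha\otimes S^\beta$ is
zero if $d>t+t'$. If $d=t+t'$, it equals the Littlewood--Richardson
coefficient $c^\mu_{\bar\alpha\bar\beta}$.
\end{lem}

\begin{proof}
In the identity of Schur functions
$s_\lambda(XY)=\sum g^\lambda_{\alpha\beta}s_\alpha(X)s_\beta(Y)$, put
$X=(1,x_1,x_2,\dots)$ and $Y=(1,y_1,y_2,\dots)$. By the branching rule, the
part of lowest degree of the left side is $s_\mu(x,y)$, and that of
$s_\alpha(X)s_\beta(Y)$ is $s_{\bar\alpha}(x)s_{\bar\beta}(y)$. These
products are linearly independent, and the lemma follows.
\end{proof}

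For the rest of this section we keep the assumptions of
Theorem~\ref{thm.gram}. Let $\nu$ be obtained from $\mu$ by removing a
horizontal strip of size $t$ if $\alpha=(n-t,t)$, and a vertical strip of
size $t$ otherwise. Set $\beta=(n-d+t,\nu)$ and
\[ V=S^\lambda\, ,\qquad A=S^\alpha\, ,\qquad B=S^\beta\, . \]
By Lemma~\ref{lem.ML} and Pieri's rule there is an equivariant embedding
$v\mapsto X_v$ of $V$ into $\Hom(A,B)$, defined over $\bbQ$. Put
\[ M(v)=X_v^*X_v\in\End(A)\, , \]
and let $E$ be the linear span of these operators. It is a $G$-module
consisting of self-adjoint operators.

Under the stabilizer of an index $i$, the module $A$ splits into two
irreducible summands, of depths $t$ and $t-1$. Let $q_i$ be the orthogonal
projection to the summand of depth $t$. Then $gq_ig^{-1}=q_{g(i)}$ for all
$g\in G$.

\begin{lem} \label{lem.E}
(a) The map $M\colon V\to E$ is dominant.

\smallskip
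(b) $q_1,\dots,q_n\in E$.
\end{lem}

\begin{proof}
(a) Let $r=\dim(E)$, so that $r^2\le\dim(A)^4\le\dim(V)$. If $0\ne\xi\in
E^*$, then $\xi\circ M$ is a non-zero quadratic form on $V$. The span of its
$G$-translates is spanned by at most $r$ of them. Their common kernel is a
proper submodule of $V$, hence is zero. Therefore $\xi\circ M$ has rank at
least $\dim(V)/r\ge r$. The differential of $M$ fails to be surjective at
$v$ only if $v$ lies in the kernel of some $\xi\circ M$. As $[\xi]$ ranges
over $\bbP(E^*)$, these kernels sweep out a set of dimension at most
$(r-1)+(\dim(V)-r)<\dim(V)$.

(b) Since $\lambda_1>\lambda_2$, the $\Sy_{n-1}$-module $V$ has a summand
$V'=S^{(n-1-d,\mu)}$ of depth $d$. Let $M'=\sum M(v_j)/(v_j,v_j)$, where the
$v_j$ form an orthogonal basis of $V'$ defined over $\bbQ$. Then $M'$
commutes with $\Sy_{n-1}$ and has positive trace. All irreducible
$\Sy_{n-1}$-summands of $B$ have depth at most $d-t$. By
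Lemma~\ref{lem.ML}, the operators $X_v$ with $v\in V'$ therefore annihilate
the summand of $A$ of depth $t-1$. Thus $M'$ is a non-zero multiple of
$q_n$.
\end{proof}

\subsection*{The cost of a covariant}
The following definition bounds the number of linear conditions on $v$ that
are needed to fix the value of a covariant on one vector of $A$. It is
modeled on the representation of formulas by matrices of linear forms in
algebraic complexity theory~\cite{valiant}.

\begin{defn} \label{def.cost}
Let $H$ be a subgroup of $G$. An $H$-equivariant polynomial map
$\Psi\colon E\to\End(A)$ has {\em $H$-cost at most $c$} if there exist an
$H$-module $R$ of dimension at most $c$, an $H$-equivariant polynomial map
$\theta\colon V\to\Hom(A,R)$ and an $H$-equivariant linear map
$\epsilon\colon A\oplus R\to A$ such that, for every $a\in A$,

\smallskip
(i) $\Psi(M(v))\,a=\epsilon(a,\theta(v)a)$ for all $v\in V$, and

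\smallskip
(ii) the non-empty fibers of $v\mapsto\theta(v)a$ are affine subspaces of
$V$.
\end{defn}

Clearly the cost does not increase if $H$ is replaced by a subgroup. Set
$c_0=\dim(A)+\dim(B)$.

\begin{lem} \label{lem.cost}
(a) A constant map with value in $\End_H(A)$ has $H$-cost $0$. The inclusion
$E\to\End(A)$ has $G$-cost at most $c_0$.

\smallskip
(b) If $\Psi_1$ and $\Psi_2$ have $H$-costs at most $c_1$ and $c_2$, then
their linear combinations and their pointwise product $\Psi_2\Psi_1$ have
$H$-cost at most $c_1+c_2$.

\smallskip
(c) If $\Psi$ has $H$-cost at most $c$, then the map
$m\mapsto\sum_{g\in H\backslash G}g^{-1}\Psi(gmg^{-1})g$ has $G$-cost at
most $[G:H]\,c$.
\end{lem}

\begin{proof}
(a) For a constant take $R=0$. For the inclusion take $R=B\oplus A$ and
$\theta(v)a=(X_va,\,X_v^*X_va)$. The fiber over $(b,a')$ is given by the
linear equations $X_va=b$ and $X_v^*b=a'$.

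(b) Take $R=R_1\oplus R_2$. For a linear combination take
$\theta=(\theta_1,\theta_2)$. For the product take
\[ \theta(v)a=\bigl(\theta_1(v)a,\ \theta_2(v)\Psi_1(M(v))a\bigr)\, . \]
By (i), the vector $\Psi_1(M(v))a$ is constant on each fiber of the first
component. Hence (ii) holds for $\theta$. Condition (i) holds with
$\epsilon(a,r_1,r_2)=\epsilon_2(\epsilon_1(a,r_1),r_2)$.

(c) Let $R'$ be the $G$-module of $H$-equivariant maps $G\to R$. Let
$\theta'(v)a$ be the map $g\mapsto\theta(gv)ga$, and let
$\epsilon'(a,r)=\sum_{g\in H\backslash G}g^{-1}\epsilon(ga,r(g))$. The
fibers in (ii) are intersections of affine subspaces.
\end{proof}

Fix a general point $x\in k^n$ and put $m_0=\sum x_iq_i$. By
Lemma~\ref{lem.E}(b), $m_0\in E$.

\begin{lem} \label{lem.Q}
For each $l=1,\dots,n$ there is a $G$-equivariant polynomial map
$Q_l\colon E\to\End(A)$ with self-adjoint values, of $G$-cost at most
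$2n^4c_0$, such that $Q_l(m_0)=q_l$.
\end{lem}

\begin{proof}
Let $D_{ij}(m)=m-(i\,j)\,m\,(i\,j)$. This map has cost at most $2c_0$ for
the stabilizer of the set $\{i,j\}$, and
\[ D_{ij}(m_0)=(x_i-x_j)(q_i-q_j)\, . \]
The operators $q_i-q_j$ are conjugate to one another. They are
diagonalizable, being self-adjoint and defined over $\bbQ$. Each has at most
four eigenvalues, because it commutes with a subgroup $\Sy_{n-2}$ under
which $A$ has four irreducible summands. Since $x$ is general, no two of the
operators $D_{ij}(m_0)$, $i<j$, have a non-zero eigenvalue in common. By
interpolation, there is a polynomial $\psi$ of degree at most $2n^2$ such
that
\[ \psi(D_{lj}(m_0))=q_l-q_j\ \text{ for $j\ne l$,}\qquad
\psi(D_{ij}(m_0))=0\ \text{ for $i,j\ne l$.} \]
Now set
\[ Q_l(m)=\frac1n\Bigl(\sum_jq_j+\sum_{i<j}\psi(D_{ij}(m))\Bigr)\, . \]
Then $Q_l(m_0)=q_l$. Evaluating $\psi$ by Horner's rule and applying
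Lemma~\ref{lem.cost}, we see that the cost is at most
$\binom n2\cdot2n^2\cdot2c_0$.
\end{proof}

\subsection*{An operator of corank one}
By a {\em formula} we mean an expression built from non-commuting variables
and scalars by addition and multiplication. Its {\em size} is the number of
occurrences of variables in it. We shall use Young's basis of $A$. It is an
orthogonal basis indexed by the standard tableaux of shape $\alpha$, and the
Jucys--Murphy element $J_l=\sum_{i<l}(i\,l)$ multiplies each basis vector by
the content of the box containing $l$; see~\cite{ov}.

\begin{lem} \label{lem.F}
There is a formula $F$ of size $O(n^6)$ such that the operator
\[ F(q_1,\dots,q_n)-F(q_1,\dots,q_n)^* \]
on $A$ has a one-dimensional kernel. The implied constant is absolute.
\end{lem}

\begin{proof}
We first express the transposition $(i\,j)$ in terms of $q_i$ and $q_j$. By
conjugation we may assume $(i,j)=(n-1,n)$. Under $\Sy_{n-2}$,
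\[ A=A_t\oplus(A_{t-1}\otimes k^2)\oplus A_{t-2}\, , \]
where $A_r$ is irreducible of depth $r$. The operators $q_n$ and
$q_{n-1}=(i\,j)\,q_n\,(i\,j)$ both act as $1$ on $A_t$ and as $0$ on
$A_{t-2}$. On $k^2$, the operator $q_n$ is the orthogonal projection to one
vector of Young's basis. In Young's orthogonal form, $(i\,j)$ acts on $k^2$
with diagonal entries $\pm1/h$, where the axial distance $h$ is $n-2t+1$ or
$n-1$. Since $h>1$, the projections $q_{n-1}$ and $q_n$ do not commute on
$k^2$, and so they generate $\End(k^2)$. Thus the three multiplicity spaces
are pairwise non-isomorphic simple modules for the algebra generated by $1$,
$q_{n-1}$ and $q_n$. This algebra is therefore the whole six-dimensional
commutant of $\Sy_{n-2}$. In particular, $(i\,j)$ is a polynomial of degree
at most five in $q_i$ and $q_j$.

It now suffices to construct a formula of size $O(n^6)$ in the adjacent
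transpositions. Every permutation and every $J_l$ has a formula of size
$O(n^2)$. Let $T$ be a standard tableau with $r\le n$ boxes. The
corresponding primitive idempotent of $k[\Sy_r]$ is
$e_T=\prod_{l\le r}\phi_l(J_l)$, where $\phi_l$ is the polynomial of degree
$2n$ which is $1$ at the content of $l$ in $T$ and $0$ at the other integers
in $[-n,n]$. Thus $e_T$ has a formula of size $O(n^4)$. If $T'$ has the same
shape as $T$, then $e_{TT'}=e_Tge_{T'}$ is non-zero for some $g\in\Sy_r$.
The element $e_{TT'}$ again has a formula of size $O(n^4)$. It annihilates
the basis vectors of $A$ whose tableaux do not begin with $T'$. On the
others it replaces $T'$ by $T$, up to a non-zero scalar.

For each diagram $\tau\subset\alpha$ we now match the standard tableaux of
shape $\tau$ in pairs, leaving at most one unmatched. We proceed by
induction on $|\tau|$. The diagram $\tau$ has at most two corners. Tableaux
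with the largest entry in a given corner are matched as in the diagram with
that corner removed. If two tableaux $T_\tau$ and $T'_\tau$ remain, we match
them with each other. Let
\[ F=\sum_\tau e_{T_\tau T'_\tau}\, , \]
where $\tau$ ranges over the diagrams for which the last step was needed.
There are at most $n^2$ such diagrams, so $F$ has size $O(n^6)$.

The matched pairs of shape $\alpha$ are precisely the pairs of tableaux
which begin with $T_\tau$ and $T'_\tau$, for some $\tau$, and agree
elsewhere. Hence $F$ takes one basis vector of each pair to a non-zero
multiple of the other, and annihilates all remaining basis vectors. It
follows that $F-F^*$ is invertible on the plane spanned by each pair. Since
$\dim(A)$ is odd, exactly one basis vector is unmatched, and it spans the
kernel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.gram}]
Put $\Psi=F(Q_1,\dots,Q_n)-F(Q_1,\dots,Q_n)^*$. Since the $Q_l$ have
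self-adjoint values, the second term is obtained by reversing all products
in $F$. By Lemmas~\ref{lem.cost} and~\ref{lem.Q}, $\Psi$ has $G$-cost
$O(n^{10})c_0$. Let $R$, $\theta$ and $\epsilon$ be as in
Definition~\ref{def.cost}.

The values of $\Psi$ are skew-adjoint operators on a space of odd dimension,
so they have non-zero kernels. The kernel of $\Psi(m_0)$ is a line. By
Lemma~\ref{lem.E}(a), the kernel of $\Psi(M(v))$ is a line $ka$ for all $v$
in a dense open subset $V^0$ of $V$. Define an equivariant map
\[ \pi\colon V^0\to\bbP(A\oplus R)\, ,\qquad
\pi(v)=[a:\theta(v)a]\, . \]
If $v'\in V^0$ and $\theta(v')a=\theta(v)a$, then $\Psi(M(v'))a=0$ by
condition (i), so that $\pi(v')=\pi(v)$. The converse is clear. By condition
(ii), $\pi$ is a linear fibration. It is not constant, because $A$ has no
invariant line. Consequently,
\[ c_G(V)\le\dim(A)+\dim(R)=O(n^{10})(f^\alpha+f^\beta)\, . \]
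Finally, $f^\alpha f^\beta\ge f^\lambda\ge(f^\alpha)^4$, so
$f^\alpha\le f^\beta$. Counting standard tableaux gives
$f^\beta\le\binom n{d-t}f^\nu\le\binom n{d-t}f^\mu$.
\end{proof}

\section{Proof of Theorems~\ref{thm1} and~\ref{thm2}}
\label{sect7}

It remains to check that the preceding sections account for every partition.
We shall need two consequences of the hook formula.

\begin{lem} \label{lem.hook}
(a) Let $\lambda=(\ell,\mu)$ be a partition of $n$ of depth $d=n-\ell$. Then
$f^\lambda\ge(en)^{-2d/\ell}\binom ndf^\mu$.

\smallskip
(b) If $n$ is sufficiently large and $\lambda_1,\lambda'_1\le n/2-n^{0.6}$,
then $f^\lambda\ge n^42^n$.
\end{lem}

\begin{proof}
(a) Write $h(\lambda)=n!/f^\lambda$ for the product of the hook lengths.
Since $\mu'_j\le d/j$,
\begin{equation} \label{e.hook}
\frac{h(\lambda)}{\ell!\,h(\mu)}
=\prod_{j=1}^\ell\Bigl(1+\frac{\mu'_j}{\ell+1-j}\Bigr)
\le\exp\Bigl(\sum_{j=1}^\ell\frac d{j(\ell+1-j)}\Bigr)
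\le(en)^{2d/\ell}\, .
\end{equation}

(b) Let $L=n/2-n^{0.6}$. Repeatedly remove the longer of the first row and
the first column of the diagram, as long as its length $\ell$ is at least
$n/100$. There are at most $100$ steps. By~\eqref{e.hook}, each step divides
$h$ by at most $(en)^{200}\ell!\le(en)^{201}(L/e)^\ell$. All hooks of the
remaining diagram have length at most $n/50\le L/e$. Hence
$h(\lambda)\le n^{O(1)}(L/e)^n$, and
\[ f^\lambda\ge n^{-O(1)}(n/L)^n\ge n^{-O(1)}\,2^n\exp(2n^{0.6})\, .
\qedhere \]
\end{proof}

\begin{prop} \label{prop.all}
Let $G=\Sy_n$ or $\Al_n$, with $n$ sufficiently large. Let $\lambda$ be a
partition of $n$ of depth $d\ge3$ with $\lambda_1\ge\lambda'_1$. Then every
irreducible $G$-submodule $V$ of $S^\lambda$ is standard.
\end{prop}

\begin{proof}
All estimates below hold for $n$ sufficiently large, uniformly in
$\lambda=(n-d,\mu)$. If $d\le10^6$, then $V=S^\lambda$ and
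Corollary~\ref{cor.bounded} applies. By Proposition~\ref{prop.large} and
Lemma~\ref{lem.hook}(b), we may therefore assume that
\[ f^\lambda<n^42^n\quad\text{and}\quad10^6<d\le n/2+n^{0.6}\, . \]
Lemma~\ref{lem.hook}(a) now gives
\begin{equation} \label{e.lower}
f^\lambda\ge n^{-3}\binom ndf^\mu\, .
\end{equation}
We will apply Theorem~\ref{thm.gram} after restricting to a subgroup
$\Sy_{n-s}$, chosen so as to make $f^\alpha$ odd.

\smallskip
{\em Step 1: the choice of $s$ and $t$.}
Choose powers of two $t_1<t_2$ as follows.

\smallskip
(A) If $d\le\sqrt n$, let $t_1=64$ and $t_2=256$.

(B) If $\sqrt n<d\le n/3$, let $n^{0.1}\le t_1<2n^{0.1}$ and
$n^{0.2}\le t_2<2n^{0.2}$.

(C) If $d>n/3$, let $n^{0.7}\le t_1<2n^{0.7}$ and
$n^{0.9}\le t_2<2n^{0.9}$.

\smallskip
\noindent
We claim that $b=\max(\mu_1,\mu'_1)$ is at least $2t_2$. In cases (A) and
(B) this follows from $b\ge\sqrt d$. In case (C), every hook of $\mu$ has
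length at most $2b$, so that
\[ \Bigl(\frac d{2eb}\Bigr)^d\le f^\mu\le f^\lambda\le3^n\le27^d\, . \]
Thus $b\ge d/(54e)\ge2t_2$, as claimed.

Put $\varepsilon=1$ if $b=\mu_1$, and $\varepsilon=-1$ otherwise. If some
power of two $t\in[t_1,t_2]$ occurs in the binary expansion of
$n-1+\varepsilon$, take this $t$ and set $s=1$. If not, then
$n-1+\varepsilon\equiv r\pmod{2t_2}$ for some $0\le r<t_1$, and we set
$t=t_2$ and $s=r+2$. In either case $t$ occurs in the binary expansion of
$n-s+\varepsilon$, and
\begin{equation} \label{e.st}
\text{either $s=1$ and $t_1\le t\le t_2$, or $s\le t_1+1$ and $t=t_2$.}
\end{equation}
Let $\alpha=(n-s-t,t)$ if $\varepsilon=1$, and $\alpha=(n-s-t,1^t)$ if
$\varepsilon=-1$. Then $f^\alpha$ equals $\binom{n-s}t-\binom{n-s}{t-1}$ or
$\binom{n-s-1}t$, respectively. Thus
$f^\alpha\equiv\binom{n-s+\varepsilon}t\pmod2$, and this is odd by Lucas'
theorem.

\smallskip
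{\em Step 2: restriction to a subgroup.}
Remove $s$ corner boxes from $\mu$, one at a time, to obtain a partition
$\tilde\lambda=(n-d,\tilde\mu)$ of $n-s$. If $\lambda_1=\lambda_2$, begin
with the last box of the second row of $\lambda$. If $\lambda=\lambda'$,
begin with the last box of the first column. Since $\lambda_1>0.4n$, these
two cases are mutually exclusive and the boxes in question are corners. Thus
$\tilde\lambda_1>\tilde\lambda_2$.

Let $H=G\cap\Sy_{n-s}$. Then $V$ contains a copy of $S^{\tilde\lambda}$ as
an $H$-module. This is the branching rule if $V=S^\lambda$. Otherwise
$G=\Al_n$ and $\lambda=\lambda'$. In this case the partition $\lambda^-$
obtained after the first removal is not self-conjugate. The $\Al_{n-1}$-module
$S^{\lambda^-}$ is therefore irreducible and stable under conjugation by
$\Sy_{n-1}$. Hence it occurs in both halves of $S^\lambda$, and so in $V$.

We now check the remaining hypotheses of Theorem~\ref{thm.gram} for
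$\tilde\lambda$, $t$ and $\alpha$. Clearly $2\le t\le(n-s)/2-1$, and the
relevant row or column of $\tilde\mu$ has length at least $2t_2-s\ge t$. By
Frobenius reciprocity and~\eqref{e.lower},
\[ f^{\tilde\lambda}\ge n^{-s}f^\lambda\ge n^{-s-3}(n/d)^d\, . \]
In cases (A), (B) and (C), the number $(n/d)^d$ is at least $n^{d/2}$,
$3^{\sqrt n}$ and $(3/2)^{n/3}$, respectively. In each case it exceeds
$n^{5t_2+3}$. Hence $f^{\tilde\lambda}\ge n^{4t_2}\ge(f^\alpha)^4$.

Theorem~\ref{thm.gram}, Lemma~\ref{lem.ind} and~\eqref{e.lower} now yield
\begin{equation} \label{e.final}
c_G(V)\le Cn^{s+10}\binom{n-s}{d-s-t}f^{\tilde\mu}
\le Cn^{s+10}\binom n{d-t}f^\mu
\le\frac{Cn^{s+13}}\rho\,f^\lambda\, ,
\end{equation}
where $\rho=\binom nd\big/\binom n{d-t}$.

\smallskip
{\em Step 3: the estimate for $\rho$.}
In all three cases $d\le n/2+t/4$, so $n-d+t\ge d+t/2$ and
\[ \rho=\prod_{i=0}^{t-1}\frac{n-d+t-i}{d-i}
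\ge\Bigl(\frac{n-d+t}d\Bigr)^t\, . \]
This is at least $n^{t/3}$ in case (A), at least $2^t$ in case (B), and at
least $\exp(t^2/(4n))$ in case (C). By~\eqref{e.st} and our choice of $t_1$
and $t_2$, each of these bounds exceeds $n^{s+14}$. Thus~\eqref{e.final}
gives $c_G(V)\le Cf^\lambda/n$. Since $\dim(V)\ge f^\lambda/2$ and
$f^\lambda\ge n^2$, Proposition~\ref{prop.crit} shows that $V$ is standard.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm1} and~\ref{thm2}]
Let $V_1$ be a faithful irreducible representation of $G$. By
Lemma~\ref{lem.red}(b) we may assume that $V_1\subset S^\lambda$, where
$\lambda_1\ge\lambda'_1$. If $\lambda$ has depth one, then $V_1=W$. In all
other cases $V_1$ is standard by Propositions~\ref{prop.wedge},
\ref{prop.22} and~\ref{prop.all}, unless $n$ is even and $\lambda=(n-2,2)$.

Every faithful representation $V$ of $G$ has the form $V_1\oplus V_2$, where
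$V_1$ is faithful and irreducible. Theorem~\ref{thm1} now follows from
Lemma~\ref{lem.red}(a).

If $n$ is even, the same lemma shows that $V$ is standard, unless $V_1$ is
$S^{(n-2,2)}$ or its sign twist and $\dim(V_2)\le n-2$. In that case $\Al_n$
acts trivially on $V_2$. This proves the first assertion of
Theorem~\ref{thm2}. If $S^{(n-2,2)}$ is standard, then by
Lemma~\ref{lem.red} there are no exceptions, and Conjecture~\ref{conj1}
holds. The converse is clear.
\end{proof}

\begin{remark} \label{rem.even}
The assumption that $n$ is odd is needed only in Proposition~\ref{prop.22}.
The isomorphism~\eqref{e.PV} holds for even $n$ as well. In that case,
however, $-1\in\Gamma$ acts non-trivially on $\cL\otimes\det(\cL)^j$ for
every $j$, so our argument does not trivialize the Severi--Brauer fibration
$\bbP(\cL)/\Gamma\dashrightarrow Y$.
\end{remark}

\begin{remark} \label{rem.small}
The lower bound on $n$ in Theorems~\ref{thm1} and~\ref{thm2} is effective,
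but it is very large, and we have made no attempt to optimize it.
Conjecture~\ref{conj1} is not decided here for small symmetric groups, such
as $\Sy_5$ and $\Sy_6$.
\end{remark}

\end{document}
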